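\documentclass[a4paper,11pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Fluctuations of Internal Aggregation Models\\ on Arbitrary Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compare \emph{internal diffusion limited aggregation} (IDLA) and \emph{rotor-router aggregation} with the \emph{divisible sandpile} on an arbitrary locally finite graph, directed or not. The largest time by which IDLA runs ahead of the sandpile has mean $\gamma_n+O(\sqrt{\gamma_n\omega_n\log n}+\omega_n\log n)$. Here $\gamma_n$ is the expected maximum of an explicit Gaussian field, $\omega_n$ is the longest time the sandpile needs to cross an edge, and the implied constant is absolute. The largest time by which IDLA lags behind obeys the same upper bound. On every graph of bounded degree this determines the size of the fluctuations up to a factor $\log n$, and on $\Z^2$ it recovers the logarithmic bound of Jerison, Levine and Sheffield. For rotor-router aggregation we show that the inner estimate given by rotor weights is accompanied on every graph by an outer estimate, at the cost of a logarithmic factor.
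\end{abstract}

\section{Introduction}

Fix an infinite, locally finite graph $G$ and a vertex $o$. In \emph{internal diffusion limited aggregation (IDLA)}, as defined by \textsc{Diaconis and Fulton} \cite{DF}, random walkers leave $o$ one after another, and each settles at the first vacant vertex it meets. We write $A_n$ for the set occupied by the first $n$ of them.

On $\Z^d$ the cluster is asymptotically a ball, by a theorem of \textsc{Lawler, Bramson and Griffeath} \cite{LBG}. At radius $r$ the error is $O(\log r)$ for $d=2$ and $O(\sqrt{\log r})$ for $d\ge3$. These bounds are due to \textsc{Jerison, Levine and Sheffield} \cite{JLS1,JLS2} and to \textsc{Asselah and Gaudilli\`ere} \cite{AG1,AG2}, and the averaged error converges to a variant of the Gaussian free field \cite{JLS3}. Other state spaces have been treated one at a time. Among them are groups of exponential growth \cite{BB}, percolation clusters \cite{Sh,DLYY}, the comb \cite{HS,AR}, the Sierpi\'nski gasket \cite{CHST,He}, mated-CRT maps \cite{BG} and cylinders \cite{BSY}.

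\emph{Rotor-router aggregation} replaces the random steps by a deterministic rule: each vertex sends successive particles to its neighbours in a cyclic order. Its cluster $R_n$ on $\Z^d$ is a ball up to a logarithmic error, see \textsc{Levine and Peres} \cite{LP1,LP3}. For the gasket see \textsc{Chen and Kudler-Flam} \cite{CK}.

In the \emph{divisible sandpile} of \cite{LP1}, a continuous mass $s$ is placed at $o$. Each vertex keeps at most one unit and passes the excess to its neighbours. The vertices that end up with a full unit form the cluster $S_s$.

The three models have the same scaling limit on $\Z^d$ \cite{LP2}. \textsc{Huss and Sava} \cite{HS} pointed out that, according to simulations, they should be close on very general graphs, and a version of this question is posed again in \cite{KSU}. The main obstacle is the outer bound. An inner bound follows from the sandpile by the argument of \cite{LBG,LP2}, but outer bounds have needed geometric input, usually estimates of harmonic measure. The criterion of \textsc{Duminil-Copin, Lucas, Yadin and Yehudayoff} \cite{DLYY} avoids harmonic measure. It assumes regular volume growth and local inner bounds, gives no sharp rate, and already fails to apply to the comb \cite{HS}.

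Our purpose is to find the size of the fluctuations without any geometric hypothesis. Since a general graph has no radius, we measure them in time. Release the IDLA particles at the times of a Poisson process of rate one, and let $T(z)$ be the time at which $z$ becomes occupied. Let $t(z)$ be the least $s$ with $z\in S_s$. The \emph{outer} and \emph{inner errors} are
\begin{equation}\label{eq:errors}
\delta_O(n)=\max_{z\in S_n}\big(t(z)-T(z)\big)_+,\qquad
\delta_I(n)=\max_{z\in S_n}\big(T(z)-t(z)\big)_+ .
\end{equation}
On $\Z^d$, an error $e$ in time is an error of order $e/r^{d-1}$ in the radius. Let $W$ be the set that the sandpile fills before $z$, and put
\[
w_z(y)=\frac{\P_y[\text{the walk leaves $W$ at $z$}]}{\P_o[\text{the walk leaves $W$ at $z$}]},
\qquad
\gamma_n=\E\max_{z\in S_n}\Big(\sum_y w_z(y)g_y\Big)_+ ,
\]
with independent standard Gaussians $g_y$. Let $\omega_n$ be the largest increase of $t$ along an edge that starts in $S_n$. Our main result, Theorem \ref{thm:main}, states that
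\begin{equation}\label{eq:main}
\big|\E\,\delta_O(n)-\gamma_n\big|\le C\Big(\sqrt{\gamma_n\omega_n\log n}+\omega_n\log n\Big),
\end{equation}
and that $\E\,\delta_I(n)$ satisfies the same upper bound as $\E\,\delta_O(n)$. The constant $C$ is absolute. The walk need not be simple or reversible, and the degrees need not be bounded.

Thus $\E\,\delta_O(n)\sim\gamma_n$ whenever $\omega_n\log n=o(\gamma_n)$. On every graph of bounded degree, the order of the fluctuations is determined up to a factor $\log n$ (Corollary \ref{cor:degree}). We know of no earlier fluctuation theorem for IDLA on general graphs. In its form, \eqref{eq:main} resembles the description of cover times by a Gaussian maximum, due to \textsc{Ding, Lee and Peres} \cite{DLP}.

The proof starts from the fact that IDLA is a divisible sandpile with independent exponential capacities. The link between exponential capacities and random walk growth rules goes back to work on porous media by \textsc{Chan, Hughes, Paterson and Sirakoff} \cite{CHPS}. Sandpiles with random data on general graphs were recently studied, for another purpose, by \textsc{Bou-Rabee, Peres and Sava-Huss} \cite{BPS}. We then let the vertices absorb mass one at a time, in the order in which the deterministic sandpile fills them. Restricting where particles may settle is an idea from \cite{AG1}, and harmonic functions with a pole at the boundary are central in \cite{JLS1}. The new point is that, in the sandpile order, the flux divided by harmonic measure satisfies a \emph{convex} recursion. Jensen's inequality then takes the place of all geometric estimates.

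Section \ref{sec:prelim} fixes the notation. In Section \ref{sec:sandpile} we describe the divisible sandpile and the weights $w_z$. Section \ref{sec:idla} contains the proof of \eqref{eq:main}, followed by examples. Section \ref{sec:rotor} gives inner and outer bounds for rotor-router aggregation with arbitrary rotors.

\section{Preliminaries}\label{sec:prelim}

Throughout, $G$ is a countably infinite set with transition probabilities $P=(p(x,y))$. We call $y$ a \emph{neighbour} of $x$ if $p(x,y)>0$. We assume that every vertex has finitely many neighbours, that every vertex can be reached from $o$, and that the walk leaves every finite set almost surely, wherever it starts. Simple random walk on an infinite, connected, locally finite graph is the main example.

We write $\one_x$ for the unit mass at $x$. Mass distributions are row vectors, so $uP(y)=\sum_xu(x)p(x,y)$. A function $H$ is \emph{harmonic} at $x$ if $PH(x)=H(x)$. For a finite set $A$, the \emph{Green function} $G_A(x,y)$ is the expected number of visits to $y$ by the walk from $x$ before it leaves $A$. The \emph{exit distribution} $q_A(x,\cdot)$ is the law of its first position outside $A$, which is $\one_x$ if $x\notin A$. They are related by
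\begin{equation}\label{eq:green}
G_A(x,\cdot)\,(P-I)=q_A(x,\cdot)-\one_x .
\end{equation}
Constants $c,C$ may change from line to line, and are absolute unless we say otherwise. The letter $n$ denotes an integer, $n\ge2$.

\begin{lem}[Maximum principle]\label{lem:max}
If $f$ has finite support and $fP\ge f$ on $\{f>0\}$, then $f\le0$.
\end{lem}
\begin{proof}
Let $Q$ be the restriction of $P$ to $F=\{f>0\}$. On $F$ we have $f\le fQ\le fQ^2\le\cdots$, and $Q^k\to0$ because the walk leaves $F$. Hence $F$ is empty.
\end{proof}

\section{Divisible Sandpile}\label{sec:sandpile}

Give each vertex $x$ a \emph{capacity} $a(x)>0$, and pour mass into $o$ at unit rate. Mass passes through full vertices according to $P$, and stays at the first vertex that is not full. In other words, if $F_s$ is the set of vertices that are full at time $s$, the mass distribution $\nu_s$ and the \emph{odometer function} $u_s$ are
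\[
\nu_s=\int_0^s q_{F_r}(o,\cdot)\,dr,\qquad u_s=\int_0^sG_{F_r}(o,\cdot)\,dr .
\]
This defines the process successively between the times at which vertices become full. We only use capacities for which these times do not accumulate. A neighbour of a full vertex receives mass at a positive, nondecreasing rate, so every vertex is eventually full. By \eqref{eq:green},
\begin{equation}\label{eq:odometer}
\nu_s=s\one_o+u_sP-u_s,\qquad 0\le\nu_s\le a,\qquad \nu_s=a\ \text{ on }\{u_s>0\}.
\end{equation}
Moreover $u_s(z)>0$ if and only if $z$ became full strictly before time $s$.

\begin{lem}[Least action]\label{lem:least}
If $u'\ge0$ has finite support and $s\one_o+u'P-u'\le a$, then $u_s\le u'$.
\end{lem}
\begin{proof}
By \eqref{eq:odometer}, Lemma \ref{lem:max} applies to $f=u_s-u'$.
\end{proof}

For $a\equiv1$ this is the usual characterization of the odometer of the divisible sandpile \cite{LP1}, so $F_s=S_s$.

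\subsection{Sandpile Weights}

In this subsection $a\equiv1$. List the vertices as $z_1=o,z_2,z_3,\dots$ in the order in which they become full, breaking ties in any way. Put $t_j=t(z_j)$, $t_0=0$ and $W_j=\{z_1,\dots,z_j\}$. Conservation of mass gives $t_j\ge j$. For $z\notin W_j$ let
\[
H_{j,z}(y)=q_{W_j}(y,z),\qquad h_j(z)=H_{j,z}(o).
\]
The function $H_{j,z}$ is harmonic on $W_j$ and equals $\one_z$ off $W_j$. Between the times $t_j$ and $t_{j+1}$, the vertex $z$ receives mass at rate $h_j(z)$. This rate is nondecreasing in $j$, so $h_{j-1}(z_j)>0$.

\begin{defn}
For $j\ge1$ set $b_j=1/h_{j-1}(z_j)$, and define the \emph{weight function} of $z_j$ by $w_j=b_jH_{j-1,z_j}$. Set $w_0=0$. With $N=|S_n|\le n$, let
\[
\sigma_n^2=\max_{j\le N}\sum_yw_j(y)^2,\qquad
\gamma_n=\E\max_{0\le j\le N}\sum_yw_j(y)g_y,
\]
\[
\omega_n=\max\big(\{1\}\cup\{t(y)-t(x):\ x\in S_n,\ p(x,y)>0\}\big).
\]
\end{defn}

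We also need the increments of the harmonic measure. Let $\rho(0,\cdot)=\one_o$, and for $i\ge1$ and $j>i\geq 0$ respectively let
\[
\rho(i,\cdot)=q_{W_i}(z_i,\cdot)/b_i,\qquad \pi(j,i)=b_j\,\rho(i,z_j).
\]
Note that $\rho(i,\cdot)$ vanishes on $W_i$. Part (a) of the next lemma is a discrete form of Hadamard's variational formula. For its use in building Gaussian fields from white noise in the continuum, see \textsc{Hedenmalm and Nieminen} \cite{HN}.

\begin{lem}\label{lem:weights}
\begin{enumerate}
\item[(a)] For $z\notin W_j$ we have $h_j(z)=\sum_{i=0}^j\rho(i,z)$. For $j\ge1$, $\pi(j,\cdot)$ is a probability vector on $\{0,\dots,j-1\}$, and
\begin{equation}\label{eq:wrec}
w_j=b_j\one_{z_j}+\sum_{i<j}\pi(j,i)\,w_i .
\end{equation}
\item[(b)] For $z\notin W_j$ and $s\le t_{j+1}$ we have $\sum_y\nu_s(y)H_{j,z}(y)=s\,h_j(z)$. For $j\geq1$,
\begin{equation}\label{eq:trec}
t_j=\sum_yw_j(y)=b_j+\sum_{i<j}\pi(j,i)\,t_i .
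\end{equation}
\item[(c)] If $t_i\le n$ and $\rho(i,z)>0$, then $t(z)\le t_i+\omega_n$. For $1\le j\le N$ we have $0\le w_j\le b_j\le\omega_n$ and $t_{j+1}\le t_j+\omega_n$.
\item[(d)] We have $n-\omega_n\le\sigma_n^2\le n\omega_n$. If all positive transition probabilities are at least $1/D$, then $\omega_n\le D\sigma_n$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) A walk that leaves $W_j$ at $z$ has left $W_{j-1}$ either at $z$ or at $z_j$. By the strong Markov property, $H_{j,z}=H_{j-1,z}+\rho(j,z)w_j$. Hence
\[
H_{j,z}=\one_z+\sum_{i=1}^j\rho(i,z)\,w_i .
\]
Evaluating at $o$, where $w_i(o)=1$, gives the formula for $h_j(z)$. The other two claims are the case of $H_{j-1,z_j}$, multiplied by $b_j$.

(b) For $s\le t_{j+1}$ the odometer $u_s$ is supported in $W_j$, where $H_{j,z}$ is harmonic. So the first identity follows from \eqref{eq:odometer}. Apply it to $H_{j-1,z_j}$ at time $t_j$, when $\nu=1$ on $W_j$, to get $t_j=\sum_yw_j(y)$. Then sum \eqref{eq:wrec} over $G$.

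(c) If $i\ge1$ and $\rho(i,z)>0$, then $z$ is a neighbour of a vertex $x$ with $t(x)\le t_i$. If $i=0$, then $z=o$ and $t(z)=1$. This proves the first claim. By \eqref{eq:trec}, $b_j$ is an average of differences $t_j-t_i\le\omega_n$. Finally, $\rho(i,z_{j+1})>0$ for some $i\le j$.

(d) The upper bound follows from $\sum w_j^2\le b_jt_j$. By Cauchy--Schwarz, $t_N^2\le N\sigma_n^2\le t_N\sigma_n^2$, and $t_N\ge n-\omega_n$ by (c). Let $y\notin W_j$ be a neighbour of $z_j$. From time $t_j$ until it is full, $y$ receives mass at rate at least $\rho(j,y)\ge1/(Db_j)$. Thus $t(y)-t_j\le Db_j=Dw_j(z_j)\le D\sigma_n$. Also $\sigma_n\ge b_1=1$.
\end{proof}

\section{Internal Diffusion Limited Aggregation}\label{sec:idla}

Let $A_0=\emptyset$. Given $A_0,\dots,A_k$, the cluster $A_{k+1}$ is obtained from $A_k$ by adding one vertex with law $q_{A_k}(o,\cdot)$. Let $\tau_1<\tau_2<\cdots$ be an independent Poisson process of rate one. The \emph{arrival time} of the $k$-th added vertex $z$ is $T(z)=\tau_k$, and the errors $\delta_O(n)$, $\delta_I(n)$ are defined by \eqref{eq:errors}.

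\begin{thm}\label{thm:main}
There is an absolute constant $C$ such that the following holds for every $G$, $P$ and $o$ as in Section \ref{sec:prelim} and every $n\ge2$. With $\Lambda_n=\sqrt{\gamma_n\omega_n\log n}+\omega_n\log n$,
\[
\big|\E\,\delta_O(n)-\gamma_n\big|\le C\Lambda_n,\qquad
\E\,\delta_I(n)\le\gamma_n+C\Lambda_n .
\]
Moreover $\E\,|\delta_O(n)-\gamma_n|\le 2\sigma_n+C\Lambda_n$ and $\E\,\delta_O(n)\ge\sigma_n/6$.
\end{thm}

Since $\gamma_n\le\sigma_n\sqrt{2\log(n+1)}$, Lemma \ref{lem:weights}(d) gives the following consequence.

\begin{cor}\label{cor:degree}
For simple random walk on a directed or undirected graph in which every vertex has at most $D$ neighbours,
\[
\frac{\sigma_n}{6}\le\E\max_{z\in S_n}|T(z)-t(z)|\le CD\,\sigma_n\log n .
\]
\end{cor}

\subsection{Exponential capacities}

Let $\xi(x)$, $x\in G$, be independent exponential variables of mean one.

\begin{prop}\label{prop:exp}
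The times at which the vertices become full, in the sandpile with capacities $\xi$, have the same joint law as the arrival times $(T(z))_{z\in G}$.
\end{prop}
\begin{proof}
Suppose that $k$ vertices have become full and form the set $A$. Suppose also that, given these vertices and their filling times, the unused capacities of the vertices outside $A$ are independent exponentials of mean one. This is true for $k=0$. The unused capacity of $z\notin A$ now decreases at rate $q_A(o,z)$, and these rates sum to one. So the next vertex becomes full after an exponential time of mean one, and independently of this time it has law $q_A(o,\cdot)$. By lack of memory, given the time and the vertex, the remaining unused capacities are again independent exponentials of mean one. The claim follows by induction.
\end{proof}

From now on IDLA is realized in this way. The order $z_1,z_2,\dots$ and all quantities derived from it still refer to the deterministic sandpile. Fix $n$, write $\omega=\omega_n$ and $\xi_j=\xi(z_j)$, and define
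\[
Y_j=\sum_yw_j(y)\big(\xi(y)-1\big),\qquad
m_+=\max_{0\le j\le N}Y_j,\qquad m_-=\max_{0\le j\le N}(-Y_j).
\]
The variable $Y_j$ depends only on $\xi_1,\dots,\xi_j$. Since $Y_j\ge-t_j$, we have $0\le m_-\le n$. We will deduce Theorem \ref{thm:main} from a pathwise statement.

\begin{thm}\label{thm:path}
Almost surely $\delta_I(n)\le m_+$ and $\delta_O(n)\ge m_-$. With probability at least $1-n^{-3}$,
\begin{equation}\label{eq:path}
\delta_O(n)\le m_-+C\Big(\sqrt{(m_++m_-)\,\omega\log n}+\omega\log n\Big).
\end{equation}
\end{thm}

\subsection{IDLA inner bound}

The next lemma is the counterpart, for exponential capacities, of the inner bound argument in \cite{LBG,LP2}. It implies the first sentence of Theorem \ref{thm:path}.

\begin{lem}\label{lem:inner}
For every $j\ge1$ we have $T(z_j)\le t_j+Y_j$.
\end{lem}
\begin{proof}
Let $\nu$ and $u$ be the mass distribution and the odometer for the capacities $\xi$ at time $s=T(z_j)$. Then $u(z_j)=0$. The function $w_j$ is nonnegative, harmonic on $W_{j-1}$ and zero off $W_j$, so $Pw_j\ge w_j$ at every vertex other than $z_j$. By \eqref{eq:odometer},
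\[
\sum_y\xi(y)w_j(y)\ge\sum_y\nu(y)w_j(y)=s\,w_j(o)+\sum_yu(y)(Pw_j-w_j)(y)\ge s .
\]
The left side equals $t_j+Y_j$ by \eqref{eq:trec}.
\end{proof}

\subsection{IDLA outer bound}

Place mass $s$ at $o$ and treat the vertices $z_1,z_2,\dots$ in turn. At its turn, $z_j$ keeps as much of the mass lying on it as its capacity allows. The rest moves according to the walk until it leaves $W_j$, with no absorption on the way. If we write the amount sent on by $z_j$ as $x_j/b_j$, then
\begin{equation}\label{eq:xrec}
x_0=s,\qquad x_j=\Big(\sum_{i<j}\pi(j,i)\,x_i-b_j\xi_j\Big)_+ .
\end{equation}
We take \eqref{eq:xrec} as the definition of $x_j$. It depends only on $\xi_1,\dots,\xi_j$. After $K$ turns, the mass lying on $y\notin W_K$ is
\[
\mu_K(y)=\sum_{i=0}^K\rho(i,y)\,x_i .
\]

\begin{lem}\label{lem:super}
For every $K\ge0$,
\[
\P\big[T(z_{K+1})<s\ \big|\ \xi_1,\dots,\xi_K\big]\le\sum_{y\notin W_K}\mu_K(y).
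\]
\end{lem}
\begin{proof}
Let $u'=\sum_{i=1}^K(x_i/b_i)\,G_{W_i}(z_i,\cdot)$. By \eqref{eq:green},
\[
s\one_o+u'P-u'=\sum_{i=0}^Kx_i\,\rho(i,\cdot)-\sum_{i=1}^K\frac{x_i}{b_i}\one_{z_i}.
\]
At $z_j$ with $j\le K$ this equals $\big(\sum_{i<j}\pi(j,i)x_i-x_j\big)/b_j$, which is at most $\xi_j$. Off $W_K$ it equals $\mu_K$. Suppose that $\mu_K\le\xi$ off $W_K$. Then Lemma \ref{lem:least} shows that the odometer for the capacities $\xi$ vanishes at $z_{K+1}$ at time $s$, so $T(z_{K+1})\ge s$. The capacities off $W_K$ are independent of $\xi_1,\dots,\xi_K$ and satisfy $\P[\xi(y)<v]\le v$. A union bound finishes the proof.
\end{proof}

As long as the positive part in \eqref{eq:xrec} has no effect, the recursion is linear and is solved by $s-t_j-Y_j$. We use this exact solution up to a deterministic index, and convexity beyond it.

\begin{prop}\label{prop:outer}
Let $\alpha,\beta\ge0$, $L>0$ and $0<\eps\le1$. For every $z\in S_n$,
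\[
\P\Big[\,t(z)-T(z)>\beta+\eps(\alpha+\beta)+L,\ \ \min(m_+,n)\le\alpha,\ \ m_-\le\beta\,\Big]
\le\frac{4\omega}{\eps}\,e^{-\eps L/(2\omega)} .
\]
\end{prop}
\begin{proof}
Write $z=z_{K+1}$ and $s=t(z)-\beta-\eps(\alpha+\beta)-L$. We may assume $s>0$. Let $k$ be the largest index with $t_k\le s-\alpha$, or $k=0$ if there is none. Then $k\le K$ and $t_{k+1}>s-\alpha$. Consider the event
\[
E=\{-\beta\le Y_i\le\alpha\ \text{ for all }i\le k\},
\]
which depends only on $\xi_1,\dots,\xi_k$. It contains $\{\min(m_+,n)\le\alpha,\ m_-\le\beta\}$, because $\alpha\ge n$ forces $k=0$. So it suffices to bound $\P[T(z)<s,\,E]$.

\emph{The linear phase.} By \eqref{eq:wrec} and \eqref{eq:trec},
\[
t_j+Y_j=\sum_{i<j}\pi(j,i)(t_i+Y_i)+b_j\xi_j .
\]
On $E$ we have $t_i+Y_i\le s$ for all $i\le k$. Induction in \eqref{eq:xrec} therefore gives
\begin{equation}\label{eq:linear}
0\le x_i=s-t_i-Y_i\le s+\beta-t_i\qquad\text{on $E$, for }i\le k .
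\end{equation}

\emph{The convex phase.} Put
\[
\theta=\frac{\eps}{\omega},\qquad \kappa=\frac{\log(1+\eps)}{\omega},\qquad \psi(v)=e^{\theta v}-1 .
\]
Then $\kappa\ge\eps/(2\omega)$ and $\theta\le(1+\eps)\kappa$. Since $e^{\kappa\omega}=1+\theta\omega$, convexity gives
\begin{equation}\label{eq:chord}
e^{\kappa v}\le1+\theta v\qquad\text{for }0\le v\le\omega .
\end{equation}
Call an index $i\le K$ \emph{active} if $t_i\ge t_{k+1}-\omega$. By Lemma \ref{lem:weights}(c), $i\leq K$ is active whenever $\rho(i,y)>0$ for some $y\notin W_k$. We claim that every active $i$ satisfies
\begin{equation}\label{eq:claim}
\E\big[\psi(x_i)\one_E\big]\le Be^{-\kappa t_i},\qquad
B=\exp\big\{\kappa(s+\beta)+\eps\kappa(\alpha+\beta+\omega)\big\}.
\end{equation}

First let $i\le k$ be active, and put $v=s+\beta-t_i$. Then $0\le v\le\alpha+\beta+\omega$, so $\theta v\le\kappa v+\eps\kappa(\alpha+\beta+\omega)$. Now \eqref{eq:claim} follows from \eqref{eq:linear}.

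Next let $k<j\le K$, and assume \eqref{eq:claim} for all smaller active indices. These include every $i$ with $\pi(j,i)>0$. For $v,v'\ge0$ we have $\psi((v-v')_+)\le e^{-\theta v'}\psi(v)$. Together with \eqref{eq:xrec} and Jensen's inequality, this yields
\[
\psi(x_j)\le e^{-\theta b_j\xi_j}\sum_{i<j}\pi(j,i)\,\psi(x_i).
\]
The variable $\xi_j$ is independent of $E$ and of $x_0,\dots,x_{j-1}$, and $\E\,e^{-\theta b_j\xi_j}=(1+\theta b_j)^{-1}$. Hence
\[
\E\big[\psi(x_j)\one_E\big]\le\frac{Be^{-\kappa t_j}}{1+\theta b_j}\sum_{i<j}\pi(j,i)\,e^{\kappa(t_j-t_i)} .
\]
In this sum $0\le t_j-t_i\le\omega$ whenever $\pi(j,i)>0$. By \eqref{eq:chord} and \eqref{eq:trec}, the sum is at most
\[
1+\theta\sum_{i<j}\pi(j,i)(t_j-t_i)=1+\theta b_j .
\]
This proves \eqref{eq:claim}.

\emph{The remaining mass.} If $y\notin W_K$, $i\le K$ and $\rho(i,y)>0$, then $i$ is active and $t_i\ge t(y)-\omega\ge t(z)-\omega$. Also
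\[
\sum_{y\notin W_K}\sum_{i\le K}\rho(i,y)=\sum_{y\notin W_K}h_K(y)=1 .
\]
Using Lemma \ref{lem:super}, the inequality $v\le\psi(v)/\theta$ and \eqref{eq:claim}, we obtain
\[
\P[T(z)<s,\,E]\le\frac{B}{\theta}\,e^{-\kappa(t(z)-\omega)}
=\frac{\omega}{\eps}\,e^{(1+\eps)\kappa\omega-\kappa L}
\le\frac{4\omega}{\eps}\,e^{-\eps L/(2\omega)} .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:path}]
Only \eqref{eq:path} remains. Since $\delta_O(n)\le n$, we may assume $\omega\le n$. For integers $\alpha,\beta\in[0,n]$, apply Proposition \ref{prop:outer} with
\[
\eps=\min\Big\{1,\sqrt{\frac{\omega\log n}{\alpha+\beta+1}}\Big\},\qquad L=\frac{C_1\omega\log n}{\eps}.
\]
We have $1/\eps\le2\sqrt n$, so each probability is at most $8n^{3/2-C_1/2}$. There are at most $n(n+1)^2$ triples $(z,\alpha,\beta)$. If $C_1$ is a large absolute constant, then with probability at least $1-n^{-3}$ none of these events occurs. In that case take $\alpha=\lceil\min(m_+,n)\rceil$ and $\beta=\lceil m_-\rceil$. We get $\delta_O(n)\le\beta+\eps(\alpha+\beta)+L$, which gives \eqref{eq:path}.
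\end{proof}

\subsection{The Gaussian field}

To pass from exponential to Gaussian variables we apply Lindeberg's exchange to a smoothed maximum, as in \textsc{Chatterjee} \cite{Ch}. We compare second derivatives multiplicatively, so that no error accumulates over the coordinates.

\begin{lem}\label{lem:gauss}
We have $|\E\,m_\pm-\gamma_n|\le C\Lambda_n$.
\end{lem}
\begin{proof}
Let $0<\eps\le\eps_0$, where $\eps_0$ is a small absolute constant, and let $\theta=\eps/\omega$. For $v\in\mathbb R^{S_n}$ put
\[
F(v)=\frac1\theta\log\sum_{j=0}^N\exp\Big(\theta\sum_yw_j(y)v_y\Big).
\]
Then $F(v)$ exceeds $\max_j\sum_yw_j(y)v_y$ by an amount between $0$ and $\theta^{-1}\log(n+1)$.

Fix all coordinates except $v_y$, and call the resulting function $f$. Then $f''/\theta$ and $f'''/\theta^2$ are the second and third central moments of $w_j(y)$ under a probability measure on the indices $j$. Since $0\le w_j(y)\le\omega$, we get $|f'''|\le\eps f''$. Consequently $f''(x)$ lies between $f''(0)e^{-\eps|x|}$ and $f''(0)e^{\eps|x|}$. By Taylor's formula, every centred variable $X$ satisfies
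\[
\tfrac12f''(0)\,\E\big[X^2e^{-\eps|X|}\big]\le\E f(X)-f(0)\le\tfrac12f''(0)\,\E\big[X^2e^{\eps|X|}\big].
\]
For $X=\pm(\xi(y)-1)$, and for $X=cg_y$ with $0\le c\le2$, both $\E[X^2e^{-\eps|X|}]$ and $\E[X^2e^{\eps|X|}]$ are of the form $(1+O(\eps))\,\E X^2$. Hence there is an absolute constant $C_2$ with
\[
\E f\big((1-C_2\eps)g_y\big)\le\E f\big(\pm(\xi(y)-1)\big)\le\E f\big((1+C_2\eps)g_y\big).
\]
Exchanging the coordinates one at a time gives the same inequalities for $F$. Therefore
\[
|\E\,m_\pm-\gamma_n|\le C_2\eps\gamma_n+\omega\log(n+1)/\eps .
\]
Now choose $\eps=\min\{\eps_0,\sqrt{\omega\log n/\gamma_n}\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:path}, the bound $\delta_O(n)\le n$, Jensen's inequality and Lemma \ref{lem:gauss},
\[
\E\,|\delta_O(n)-m_-|\le C\sqrt{\E[m_++m_-]\,\omega\log n}+C\omega\log n+n^{-2}\le C\Lambda_n .
\]
Together with $\delta_I(n)\le m_+$ and Lemma \ref{lem:gauss}, this proves the first two inequalities.

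The product exponential law satisfies the Poincar\'e inequality $\operatorname{Var}f\le4\,\E|\nabla f|^2$, see \cite{BL}. Since $m_-$ is a $\sigma_n$-Lipschitz function of $\xi$, we get $\E|m_--\E m_-|\le2\sigma_n$. The third inequality follows.

Finally, choose $j$ with $\E Y_j^2=\sigma_n^2$. Then $\E Y_j^4=3\sigma_n^4+6\sum_yw_j(y)^4\le9\sigma_n^4$, and H\"older's inequality gives $\E|Y_j|\ge\sigma_n/3$. As $Y_j$ is centred, $\E\,\delta_O(n)\ge\E(-Y_j)_+\ge\sigma_n/6$.
\end{proof}

\subsection{Shape theorems}

For the cluster with exactly $n$ particles we obtain the following inclusions.

\begin{cor}\label{cor:shape}
Let $e_n=C\big(\sigma_{2n}\sqrt{\log n}+\omega_{2n}\log n\big)$, with a large absolute constant $C$. If $e_n\le n/2$, then with probability at least $1-n^{-2}$,
\[
S_{n-e_n}\subset A_n\subset S_{n+e_n}.
\]
In this case $e_n\le C'\sqrt{n\,\omega_{2n}\log n}$.
\end{cor}
\begin{proof}
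We use the above results with $2n$ in place of $n$. For $|\theta|\le1/(2\omega_{2n})$ we have $\E\,e^{\theta Y_j}\le e^{\theta^2\sigma_{2n}^2}$. By Chernoff's bound and a union bound, $m_\pm\le C_3(\sigma_{2n}\sqrt{\log n}+\omega_{2n}\log n)$ with probability at least $1-n^{-4}$. With the same probability $|\tau_n-n|\le C_3\sqrt{n\log n}$, and $n\le\sigma_{2n}^2$ by Lemma \ref{lem:weights}(d). So by Theorem \ref{thm:path}, with probability at least $1-n^{-2}$, each of $\delta_I(2n)$, $\delta_O(2n)$ and $|\tau_n-n|$ is at most $e_n/2$.

The inner inclusion is then immediate. If the outer one failed, $A_n$ would contain a neighbour $z$ of $S_{n+e_n}$ with $n+e_n<t(z)\le n+e_n+\omega_{2n}\le2n$. This would give $T(z)>n+e_n/2\ge\tau_n$, a contradiction. The last claim follows from Lemma \ref{lem:weights}(d).
\end{proof}

Thus a shape theorem holds as soon as the sandpile crosses edges in time $o(n/\log n)$. We illustrate the results with three examples, in which the constants may depend on the graph.

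\emph{Euclidean lattices.} Let $d\ge2$, and let $r(s)$ be the radius of a ball of volume $s$. By \cite[Theorem 1.3]{LP1}, $S_s$ lies between the lattice balls of radii $r(s)\pm C$. With $r=r(n)$, this gives $\omega_n\le Cr^{d-1}$. It also shows that, for $z=z_j\in S_n$, the set $W_j$ lies in the lattice ball $B$ of radius $|z|+C$. Hence $w_j(y)\le\omega_nG_B(y,z)$.

Let $p^B_k$ be the transition kernel killed at the exit time $\tau$ of $B$. The gambler's ruin estimate \cite[Chapter 5]{LL} and the Markov property give $\P_z[\tau>k]\le Ck^{-1/2}e^{-ck/r^2}$. Splitting a loop into three parts and using symmetry, we get $p_k^B(z,z)\le Ck^{-d/2}\,\P_z[\tau\ge\lfloor k/3\rfloor]^2$. Therefore
\[
\sum_yG_B(y,z)^2=\sum_{k\ge0}(k+1)\,p_k^B(z,z)\le C+C\sum_{k\ge1}k^{-d/2}e^{-ck/r^2}\le C\log r .
\]
So $e_n\le Cr^{d-1}\log r$, and almost surely $A_n$ lies between the balls of radii $r\pm C\log r$ for all large $n$. For $d=2$ this is the main theorem of \cite{JLS1}.

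\emph{The comb.} By \cite[Section 3]{HS}, the sandpile on the comb satisfies
\[
t(x,y)^{1/3}=|x|/k+\sqrt{|y|/l}+O(1),\qquad k=(3/2)^{2/3},\quad l=\tfrac12(3/2)^{1/3}.
\]
Hence $\omega_n\le Cn^{2/3}$ and $e_n\le Cn^{5/6}\sqrt{\log n}$. The outer bound that was left open in \cite{HS}, and first proved in \cite{AR}, thus follows from the shape of the sandpile alone.

\emph{A tree of quadratic growth.} Take the rooted tree in which the vertices at levels $1,2,4,8,\dots$ have two children and all others have one. The sandpile fills it level by level, and $S_n$ has radius $r\asymp\sqrt n$, so $\omega_n\asymp r$. Let $z_j\in S_n$ be the first vertex in our list on the last branching level of $S_n$. Then $b_j\asymp r$, and by gambler's ruin $w_j\ge b_j/2$ on at least $cr$ ancestors of $z_j$. So $\gamma_n\ge c\sigma_n\ge cr^{3/2}$, and Theorem \ref{thm:main} gives $\E\,\delta_O(n)\sim\gamma_n$.

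\section{Rotor-Router Aggregation}\label{sec:rotor}

In this section $P$ is simple random walk on a directed or undirected graph. Each vertex has an arbitrary cyclic order of its neighbours and an arbitrary initial rotor. A \emph{move} advances the rotor at a vertex and sends one particle along it. The move is \emph{legal} if the vertex holds at least two particles. Starting with $n$ particles at $o$, every maximal sequence of legal moves ends with one particle on each vertex of $R_n$, by the abelian property \cite{DF}.

We use the least action principle, see \textsc{Friedrich and Levine} \cite{FL}. It says that a sequence of moves, legal or not, which leaves at most one particle on each vertex makes at least as many moves at each vertex as any legal sequence. Indeed, consider the first moment at which a legal sequence would exceed it at some vertex. That vertex has then sent the same number of particles and received no more, so it holds at most one.

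\subsection{Rotor Weights}

Suppose that all moves are made from a finite set $W$ on which $H$ is harmonic. A complete turn of a rotor does not change the sum of $H$ over all particles. The total change of this sum is therefore, in absolute value, at most
\begin{equation}\label{eq:HP}
V_W(H)=\sum_{x\in W}\ \sum_{y:\,p(x,y)>0}|H(x)-H(y)| .
\end{equation}
This is the estimate of \textsc{Holroyd and Propp} \cite{HP}, which was used for inner bounds in \cite{HS}. Define
\[
\Theta_n=\max\Big\{\frac{V_{W_j}(H_{j,z})}{h_j(z)}:\ j\le|S_n|,\ z\notin W_j,\ h_j(z)>0\Big\}.
\]

\begin{thm}\label{thm:rotor}
Let $M=2(\Theta_{2n}+\omega_{2n})$ and $e=2M\log_2(2M)$, and assume $e\le n$. Then, for all rotor sequences and initial rotors,
\[
S_{n-\Theta_{2n}}\subset R_n\subset S_{n+e}.
\]
\end{thm}
\begin{proof}
Write $\Theta=\Theta_{2n}$ and $\omega=\omega_{2n}$. We route the particles in stages. In stage $j$, if $z_j$ holds any particles, one of them \emph{settles} and never moves again. The others move until they leave $W_j$, and wait there. Each stage is finite, because a vertex that is visited infinitely often passes this property on to its neighbours.

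Let $N_j(z)$ be the number of particles waiting at $z\notin W_j$ after stage $j$. It is zero if $h_j(z)=0$. Let $O_j\subset W_j$ be the set of settled particles. By \eqref{eq:HP}, for $t_j\le2n$,
\begin{equation}\label{eq:flux}
\Big|N_j(z)+\sum_{y\in O_j}H_{j,z}(y)-n\,h_j(z)\Big|\le\Theta\,h_j(z).
\end{equation}

\emph{The inner bound.} Let $k$ be the last index with $t_k\le n-\Theta$. Suppose that $j\le k$ and $O_{j-1}=W_{j-1}$. By \eqref{eq:flux} and \eqref{eq:trec},
\[
N_{j-1}(z_j)\ge\frac{n-\Theta}{b_j}-\Big(\frac{t_j}{b_j}-1\Big)\ge1 .
\]
Hence $O_k=W_k$. All moves of the first $k$ stages are made from vertices with a settled particle, so they are legal. Thus $S_{n-\Theta}=W_k\subset R_n$.

\emph{A bound on the flux.} Let $j\ge k$, $t_j\le2n$ and $z\notin W_j$. For $y\notin W_k$, Lemma \ref{lem:weights}(a) and (c) give
\[
\nu_{t_k}(y)=\sum_{i\le k}\rho(i,y)(t_k-t_i)\le\omega\,h_k(y).
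\]
Also $\sum_{y\notin W_k}h_k(y)H_{j,z}(y)=h_j(z)$ by the strong Markov property. With Lemma \ref{lem:weights}(b) we conclude that $\sum_{y\in W_k}H_{j,z}(y)\ge(t_k-\omega)h_j(z)$. Since $W_k\subset O_j$ and $t_k\ge n-\Theta-\omega$, \eqref{eq:flux} yields
\begin{equation}\label{eq:fluxbound}
N_j(z)\le M\,h_j(z).
\end{equation}

\emph{The outer bound.} For $t_j\le s<t_{j+1}$ let $U(s)=\sum_zN_j(z)$ be the number of unsettled particles. It is nonincreasing in $s$, and $U(t_k)\le M$. Let $t_k\le s\le s+2M\le2n$. The sandpile delivers mass to $z$ at rate $h_j(z)$, and delivers one unit in total. So by \eqref{eq:fluxbound}, each vertex contributes at most $M$ to $\int_s^{s+2M}U$. A vertex that contributes holds a waiting particle, and will receive a settled particle after time $s$. There are at most $U(s)$ such vertices. Therefore
\[
2M\,U(s+2M)\le\int_s^{s+2M}U\le M\,U(s),
\]
and $U$ halves in time $2M$. After $\lfloor\log_2M\rfloor+1$ halvings, $U<1$. Hence all particles have settled by time $t_k+e\le n+e$, at distinct vertices, and none has ever left $S_{n+e}$. By the least action principle, the legal process uses only edges that were used here. So $R_n\subset S_{n+e}$.
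\end{proof}

\subsection{Rotor-router Aggregation on Graphs of Bounded Degree}

On undirected graphs of bounded degree, $\Theta_n$ can also be controlled by $\omega_n$ alone.

\begin{cor}\label{cor:rotor}
Let $G$ be undirected with degrees at most $D$. There is a constant $C_D$ such that, if $e=C_D\sqrt{n\,\omega_{2n}}\,(\log n)^{3/2}\le n$, then $S_{n-e}\subset R_n\subset S_{n+e}$ for all rotor sequences and initial rotors.
\end{cor}
\begin{proof}
By Theorem \ref{thm:rotor} it suffices to prove that $\Theta_n\le C_D\sqrt{n\omega_n\log n}$ whenever $\omega_n\le n$. Fix $1\le j\le|S_n|$ and $z\notin W_j$ with $h=h_j(z)>0$, and let $H=H_{j,z}$. The vertex $z$ has a neighbour $z_i\in W_j$, so $h\ge\rho(i,z)\ge1/(D\omega_n)$.

Sums over $f$ will run over the edges with an endpoint in $W_j$. Let $H_f^-\le H_f^+$ be the values of $H$ at the endpoints of $f$, and let $\nabla_f=H_f^+-H_f^-$. For $0<\ell<1$, sum the equation $PH=H$, weighted by the degree, over $\{x\in W_j:H(x)>\ell\}$. The current that leaves this set towards $\{H\le\ell\}$ equals the current that enters it from $z$, and this is at most $D$. Including the edges at $z$, the edges with $H_f^-\le\ell<H_f^+$ thus satisfy $\sum\nabla_f\le2D$. Integrating against $d\ell/(\ell+h)$ gives
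\[
\sum_f\frac{\nabla_f^2}{H_f^++h}\le2D\log(1+1/h).
\]
By Lemma \ref{lem:weights}(b), $\sum_{y\in W_j}H(y)\le nh$. Hence
\[
\sum_f(H_f^++h)\le D(1+2nh)\le D(D+2)\,nh .
\]
By Cauchy--Schwarz, $V_{W_j}(H)\le2\sum_f\nabla_f\le C_D\sqrt{nh\log n}$. Dividing by $h\ge1/(D\omega_n)$ completes the proof.
\end{proof}

\paragraph*{Remarks.}
Poisson time is only a convenience. If $T(z)$ is replaced by the index of the particle that settles at $z$, then $\delta_O(n)$ changes by at most $\max_{k\le n}|\tau_k-k|$, whose mean is at most $2\sqrt n$.

The term $\omega_n\log n$ cannot be removed from the bound on $\delta_I$. Let $o$ be followed by layers of $m$ vertices each, let the walk always jump to a uniform vertex of the next layer, and take $n=m^2+1$. Then $\omega_n=m$, $\sigma_n\le2m$ and $\gamma_n\le Cm\sqrt{\log m}$. A vertex $z$ of the first layer has $t(z)=1+m$ and $T(z)=\xi(o)+m\xi(z)$, so $\E\,\delta_I(n)\ge m(\log m-1)$.

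When $\gamma_n$ is smaller than $\omega_n\log n$, our bounds are in general sharp only up to a logarithmic factor. For instance, on $\Z^d$ with $d\ge3$ they do not reach the order $\sqrt{\log r}$ of \cite{AG2,JLS2}. We have no matching lower bound for $\delta_I$ alone, nor for rotor-router aggregation. It would also be of interest to have a local version of Theorem \ref{thm:main}, in which the error at $z$ is governed by the weights near $z$ rather than by the worst vertex of $S_n$.

\end{document}
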